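\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Uniq}{Uniq}

\title{Supercritical sharpness and the unbounded excursion component\\ of a Gaussian field with polynomially decaying covariance}
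\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove supercritical sharpness for the excursion sets of smooth stationary Gaussian fields on $\R^d$, $d\ge3$. At every level below the critical one, all macroscopic components in a large box are joined after an arbitrarily small decrease of the level, outside an event of stretched exponentially small probability. We assume only that the covariance decays like some power of the distance, and that the support of the spectral measure contains a sphere or has positive measure. The result thus covers monochromatic random waves, band-limited fields and Cauchy fields.

As a consequence, at all but countably many supercritical levels the unbounded component is unique, and a large box contains a single giant component whose volume is concentrated. The proof uses neither positive association nor finite energy. It combines a Gaussian comparison inequality for connection thresholds, the OSSS inequality, and an approximation theorem on cones.
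\end{abstract}

\section{Introduction}

\subsection{Background}
Let $f$ be a smooth, centred, stationary Gaussian field on $\R^d$ with covariance $K(x)=\E[f(0)f(x)]$. Write $\{f>\ell\}_\infty$ for the union of the unbounded components of the excursion set $\{f>\ell\}$, and put
\[
\theta(\ell)=\P(0\in\{f>\ell\}_\infty),\qquad \ell_c=\sup\{\ell:\theta(\ell)>0\}.
\]
The critical level $\ell_c$ is finite under very weak decay conditions \cite{Mui23}. In the plane it equals $0$ in great generality \cite{MRV}, while it is positive for the Bargmann--Fock field when $d\ge3$ \cite{DRRV}.

A principal example is the \emph{monochromatic random wave}, whose spectral measure is uniform on the unit sphere. It is the local limit of random spherical harmonics, and Sarnak conjectured that for $d\ge3$ it has a giant nodal component; see the discussion in \cite{DRRV,Sev24}. The usual tools of percolation theory fail for this field. Its covariance oscillates and decays like $|x|^{-(d-1)/2}$, and it has no white-noise representation. Moreover it solves $\Delta f+f=0$, so it cannot be modified locally or made positive on a large ball.

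\subsection{The supercritical phase}
The inequality $\ell<\ell_c$ says nothing by itself about finite boxes. To describe the unbounded component one needs \emph{supercritical sharpness}, the statement that large components join locally with high probability. For Bernoulli percolation this follows from the theorem of Grimmett and Marstrand \cite{GM}; see \cite{DERST} for transitive graphs. For the discrete Gaussian free field it is due to Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS}.

Much less is known for smooth fields in dimension $d\ge3$. Severo \cite{Sev22} proved percolation in slabs for $f=q*W$, where $W$ is white noise and the kernel $q\ge0$ decays with exponent $\beta>d$. He left open local uniqueness, the range $\beta\le d$, and monochromatic waves. Muirhead \cite{Mui24} proved subcritical sharpness for strongly correlated fields with a finite-range decomposition, and raised the supercritical problem. Chiarini, Muirhead and Nitzschner \cite{CMN} record sharpness, with local uniqueness taken in the sprinkled sense, as the open hypothesis under which their bounds on disconnection probabilities match.

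The same gap appears in the limit theorems of McAuley \cite{McA1,McA2} and of Cheng, Liu, Shao and Xu \cite{CLSX} for the unbounded component. These require positivity and fast decay. When $-\ell_c\le\ell<\ell_c$ they also \emph{assume} that large bounded components are rare, which is condition (M5) of \cite{CLSX}.

Even uniqueness of the unbounded component is delicate. Severo \cite{Sev24} proved it when the spectral density is bounded below near the origin, and noted that it remains open for monochromatic waves.

\subsection{Our contributions}
We prove sprinkled local uniqueness at every supercritical level, for any polynomial rate of decay and with no assumption of positivity, symmetry or white-noise representation. We deduce uniqueness of the unbounded component, and concentration of its volume, at every supercritical continuity point of $\theta$. Table~\ref{tab} compares this with earlier work.

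\begin{table}[ht]
\centering\small
\begin{tabularx}{\textwidth}{@{}l>{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}Xc@{}}
\toprule
Reference & Main hypotheses & Conclusion for $\ell<\ell_c$ & Random waves\\
\midrule
\cite{Sev22} & $q\ge0$, $\beta>d$ & Percolation in slabs & no\\
\cite{Sev24} & Spectral density bounded below near $0$ & Uniqueness & no\\
\cite{CLSX} & $q\ge0$, $\beta>3d$ or more, (M5) & Central limit theorems & no\\
Theorem~\ref{thm:sharp} & Assumption~\ref{ass} & Sprinkled local uniqueness & yes\\
Theorems~\ref{thm:unique}, \ref{thm:volume} & Assumption~\ref{ass}, $\theta$ continuous at $\ell$ & Uniqueness, giant component & yes\\
\bottomrule
\end{tabularx}
\caption{Supercritical results for smooth Gaussian fields in dimension $d\ge3$.}\label{tab}
\end{table}

The standard proofs merge two components wherever they come close to each other. We cannot do this, and we postpone all merging to the last step. First we show that every long component becomes nearly space-filling when the level is slightly lowered. Next we show that such components can be continued in any direction, so that each unbounded component reaches infinity inside a fixed cone. On a union of curves in a cone, the Cameron--Martin space approximates every continuous function vanishing at infinity. One shift of the field then joins all unbounded components.

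Section~\ref{sec:main} contains the main results and Section~\ref{sec:aux} the auxiliary lemmas. The theorems are derived from the lemmas in Section~\ref{sec:proofs}. The lemmas are proved in Section~\ref{sec:lemmas}, except for the density estimate, which occupies Section~\ref{sec:dense}.

\section{Main results}\label{sec:main}
Distances and diameters refer to the supremum norm $|x|$, and $|A|$ is the volume of a set $A$. We write $\Lambda_n=[-n,n]^d$ and $\Lambda_n(x)=x+\Lambda_n$. The following assumption is in force throughout.

\begin{assumption}\label{ass}
The dimension is $d\ge3$, and $f$ is a centred, stationary, almost surely $C^1$ Gaussian field on $\R^d$ with $K(0)=1$. Moreover:
\begin{enumerate}[label=(A\arabic*)]
\item $|K(x)|\le C(1+|x|)^{-\alpha}$ for some $\alpha\in(0,1]$ and $C<\infty$;
\item the support of the spectral measure contains a Euclidean sphere of positive radius, or has positive Lebesgue measure.
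\end{enumerate}
\end{assumption}

For isotropic fields (A2) follows from (A1), and it holds for every field $q*W$. Thus Assumption~\ref{ass} covers monochromatic waves, fields with uniform spectral measure on an annulus, Cauchy fields of any exponent, and all the fields in \cite{Sev22,CLSX}.

Let $\Uniq_n(\ell,\eps)$ be the event that all paths in $\{f>\ell\}\cap\Lambda_n$ of diameter at least $n/10$ lie in one component of $\{f>\ell-\eps\}\cap\Lambda_{2n}$.

\begin{theorem}\label{thm:sharp}
There is $\gamma>0$ such that for every $\ell<\ell_c$ and $\eps>0$ there is $C<\infty$ for which, for all $n\ge1$, each of the following events has probability at least $1-Ce^{-n^\gamma}$:
\begin{enumerate}[label=(\roman*)]
\item $\Uniq_n(\ell,\eps)$;
\item $\Lambda_n$ meets $\{f>\ell\}_\infty$;
\item every component of $\{f>\ell\}$ that meets $\Lambda_1$ and has diameter at least $n$ is contained in $\{f>\ell-\eps\}_\infty$.
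\end{enumerate}
\end{theorem}

Call a component of $\{f>\ell\}$ \emph{stable} if it contains an unbounded component of $\{f>\ell'\}$ for some $\ell'>\ell$.

\begin{theorem}\label{thm:unique}
Almost surely, for all $\ell<\ell_c$, the set $\{f>\ell\}$ has exactly one stable component. If $\theta$ is continuous at $\ell<\ell_c$, then almost surely this is the only unbounded component. In particular the unbounded component is almost surely unique for all but countably many $\ell<\ell_c$.
\end{theorem}

\begin{theorem}\label{thm:volume}
There is $\gamma>0$ with the following property. Let $\ell<\ell_c$ be a continuity point of $\theta$ and let $\delta>0$. Then, for some $C<\infty$ and all $n\ge1$, with probability at least $1-Ce^{-n^\gamma}$:
\begin{enumerate}[label=(\roman*)]
\item the set $\{f>\ell\}_\infty\cap\Lambda_n$ and the largest component of $\{f>\ell\}\cap\Lambda_n$ both have volume within $\delta|\Lambda_n|$ of $\theta(\ell)|\Lambda_n|$;
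\item every other component of $\{f>\ell\}\cap\Lambda_n$ has volume at most $\delta|\Lambda_n|$.
\end{enumerate}
\end{theorem}

For spherical ensembles in dimension two, results of the type of Theorem~\ref{thm:volume} are due to Muirhead and Wigman \cite{MW}.

\begin{remark}
Part (iii) of Theorem~\ref{thm:sharp} is the sprinkled form of (M5). We do not prove it with $\eps=0$, nor do we prove that $\theta$ is continuous on $(-\infty,\ell_c)$. So at a prescribed supercritical level, for instance $\ell=0$ when $\ell_c>0$, we obtain Theorem~\ref{thm:sharp} and uniqueness of the stable component. We do not exclude further unbounded components at that level which disappear as soon as the level is raised.
\end{remark}

\section{Auxiliary lemmas}\label{sec:aux}
Constants $c,C$ may change from line to line. Unless stated otherwise they may depend on the law of $f$ and on $\ell$ and $\eps$. Since $f$ is $C^1$, the kernel $K$ is Lipschitz, and the Borell--TIS inequality gives
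\begin{equation}\label{eq:grad}
\P\Big(\sup_{\Lambda_{4n}}|\nabla f|>\log n\Big)\le Ce^{-c(\log n)^2}.
\end{equation}
By (A1), $f$ is ergodic. For $\cB\subset C(\R^d)$, let $\dist(g,\cB)$ be the distance in the uniform norm, and let $\cB^w=\{g:\dist(g,\cB)<w\}$. A \emph{lattice path} in $a\Z^d$ has steps of supremum norm $a$.

\subsection{Two Gaussian inequalities}
A \emph{circuit} of depth $0$ on $\R^V$, with $V$ finite, is a coordinate function. A circuit of depth $D$ and fan-in $M\ge2$ is a function $c\pm\max(F_1,\dots,F_k)$, where $c\in\R$, $k\le M$, and the $F_i$ are circuits of depth less than $D$ and fan-in $M$. Minima can be formed in two steps.

\begin{lemma}\label{lem:compare}
Let $X,Y$ be Gaussian vectors in $\R^V$ with the same mean, whose covariances differ by at most $\kappa$ in each entry. Let $F$ be a circuit of depth $D\ge1$ and fan-in $M$. Then for $s\in\R$ and $\eps>0$, with an absolute constant $C$,
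\[
\P(F(X)>s)\le\P(F(Y)>s-\eps)+C\kappa\eps^{-2}D^2\log M .
\]
\end{lemma}

\begin{lemma}\label{lem:conc}
Let $G:C(\R^d)\to[0,1]$ depend only on the restriction to a bounded set, and suppose $|G(g)-G(g')|\le\|g-g'\|_\infty/w$. For an integer $k\ge2$, let $F$ be the average of $G(f(v+\cdot))$ over $v\in\Z^d\cap[0,k)^d$. Then, with $c,C$ depending only on the law of $f$,
\[
\P(|F-\E F|\ge t)\le C\exp\big(-ctw\sqrt{\log k}\big),\qquad t>0.
\]
\end{lemma}

\subsection{Long components are dense}
Put $A=12+10/\alpha$ and, for an integer $n$, $m=m(n)=\lfloor n/(\log n)^A\rfloor$.

\begin{lemma}\label{lem:dense}
Fix $\ell\in\R$ and $\eps>0$. There is $A'>0$ such that, for all large $n$ and $\eta=(\log\log n)^{-A'}$, the following holds with probability at least $1-1/\log n$. Every path in $\{f>\ell\}\cap\Lambda_{2n}$ from $\Lambda_n$ to $\partial\Lambda_{2n}$ lies in a component $\cC$ of $\{f>\ell-\eps\}\cap\Lambda_{4n}$ such that $|\cC\cap X|\ge\eta(5m)^d$ for some cube $X\subset\Lambda_{3n}$ of side $3m$.
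\end{lemma}

\subsection{Renormalisation}
Let $u<\ell$ and $L\ge1$. An \emph{$(\ell,u)$-marking at scale $L$} assigns to each $g\in C(\R^d)$ a finite, possibly empty, family $\cM(g)$ of nonempty path-connected subsets of $\{g>u\}\cap\Lambda_{30L}$. The family must depend only on $g|_{\Lambda_{30L}}$. For $z\in\Z^d$ put $\cM_z=Lz+\cM(g(Lz+\cdot))$. The site $z$ is \emph{good} if:
\begin{enumerate}[label=(G\arabic*)]
\item every path in $\{g>\ell\}\cap\Lambda_{4L}(Lz)$ from $\Lambda_L(Lz)$ to $\partial\Lambda_{4L}(Lz)$ is connected to a member of $\cM_z$ in $\{g>u\}\cap\Lambda_{40L}(Lz)$;
\item whenever $|z'-z|=1$, every member of $\cM_z$ is connected to a member of $\cM_{z'}$ in $\{g>u\}\cap\Lambda_{40L}(Lz)$.
\end{enumerate}
Otherwise $z$ is \emph{bad}. Goodness involves no uniqueness: the members of $\cM_z$ need not be connected to one another. Let $\cB$ be the set of $g$ for which $0$ is bad. The marking is \emph{admissible} if $\P(f\in\cB^w)\le w^{C_0}$ for some $w\in(0,1/2]$, where $C_0$ is the constant of the next lemma.

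\begin{lemma}\label{lem:renorm}
There are $C_0,\gamma_0>0$, depending only on the law of $f$, with the following property. For every admissible marking there are a random set $\cI\subset\Z^d$ of sites that are good for $f$, a constant $C$, and events $\cE_R$, $R\in\mathbb N$, such that $\P(\cE_R^c)\le Ce^{-R^{\gamma_0}}$ and on $\cE_R$:
\begin{enumerate}[label=(\alph*)]
\item every lattice path in $\Lambda_R$ of diameter greater than $\sqrt R$ meets $\cI$;
\item if $\pi$ is a lattice path in $\Lambda_R$ with endpoints in $\cI$, these endpoints are joined by a path of good sites within distance $2\sqrt R$ of $\pi$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:marking}
For every $\ell\in\R$ and $\eps>0$ there is an admissible $(\ell,u)$-marking with $u>\ell-\eps$.
\end{lemma}

\subsection{Approximation on a cone}
The last lemma is the only place where (A2) is used. Write $x=(x_1,x')$ and $\mathcal K=\{x:\|x'\|_2\le x_1\}$. Let $\mathcal H_0$ be the countable set of finite sums $\sum_ic_iK(\cdot-z_i)$ with $c_i\in\mathbb Q$ and $z_i\in\mathbb Q^d$. Its elements vanish at infinity and belong to the Cameron--Martin space $\mathcal H$ of $f$.

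\begin{lemma}\label{lem:runge}
Let $\Gamma$ be a locally finite union of compact segments, contained in a translate of $\mathcal K$. For every $\psi\in C_c(\R^d)$ and $\eps>0$ there is $h\in\mathcal H_0$ with $|h-\psi|<\eps$ on $\Gamma$.
\end{lemma}

\section{Proofs of the main theorems}\label{sec:proofs}
Fix an admissible marking. Rounding $x/L$ to $\Z^d$ turns a continuous path into a lattice path. Hence Lemma~\ref{lem:renorm}, (G1) and (G2) give the following on $\cE_R$, for $R\ge100$.
\begin{enumerate}[label=(P\arabic*)]
\item For every path in $\{f>\ell\}\cap\Lambda_{LR}$ of diameter at least $2L\sqrt R$, there is $z\in\cI$ on the rounded path such that the path is connected to a member of $\cM_z$ in $\{f>u\}\cap\Lambda_{40L}(Lz)$.
\item If $\pi\subset\Lambda_R$ is a lattice path from $z\in\cI$ to $z'\in\cI$, then every member of $\cM_z$ is connected to a member of $\cM_{z'}$ in $\{f>u\}$, within distance $6L\sqrt R$ of $L\pi$.
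\end{enumerate}
By the Borel--Cantelli lemma, almost surely $\cE_R$ holds for all large $R$.

\subsection{A qualitative statement}
\begin{proposition}\label{prop:qual}
For every $\ell\in\R$ and $\eps>0$, almost surely:
\begin{enumerate}[label=(\roman*)]
\item all unbounded components of $\{f>\ell\}$ lie in one component of $\{f>\ell-\eps\}$;
\item $\Uniq_n(\ell,\eps)$ holds for all large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the marking of Lemma~\ref{lem:marking}, and a realisation for which $\cE_R$ holds for all large $R$.

\emph{Step 1: paths in a cone.} By Lemma~\ref{lem:renorm}(a), for all $k$ from some $k_0$ on we can choose $z_k\in\cI$ on the segment $[2^k,2^{k+1}]e_1$. Choose one point in each member of $\cM_{z_k}$, and let $P_k$ be the resulting finite set. By (P2), every point of $P_{k+1}$ is joined to a point of $P_k$ by a polygonal path in $\{f>u\}$ that stays within distance $CL2^{k/2}$ of the segment $[Lz_k,Lz_{k+1}]$. Let $\Gamma$ be the union of these paths, one for each point and each $k\ge k_0$, and of the segments between all pairs of points of $P_{k_0}$.

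The set $\Gamma$ is connected, contains every $P_k$, and satisfies the hypotheses of Lemma~\ref{lem:runge}. Choose $\psi\ge0$ in $C_c(\R^d)$ with $f+\psi>u$ on the added segments. The lemma gives $h\in\mathcal H_0$ such that $f+h>u-\eps$ on $\Gamma$.

\emph{Step 2: the shift.} Take $k\ge k_0$ so large that $|h|<\eps$ outside $\Lambda_{2^{k-1}L}$. Let $\cC$ be an unbounded component of $\{f+h>\ell+\eps\}$. After increasing $k$, it contains a path that crosses the annulus $\{2^kL\le|x|\le2^{k+1}L\}$ and stays inside it. On this path $f>\ell$. Apply (P1), and then (P2) to a lattice path in $\{2^k\le|z|\le2^{k+1}\}$ ending at $z_k$. This connects the path to $P_k$ in $\{f>u\}\setminus\Lambda_{2^{k-1}L}$, where $f+h>u-\eps$. So $\cC$ is connected to $\Gamma$ in $\{f+h>u-\eps\}$. Hence $f+h$ belongs to
\[
\mathcal U=\{g:\text{all unbounded components of }\{g>\ell+\eps\}\text{ lie in one component of }\{g>\ell-2\eps\}\}.
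\]
Since $\mathcal H_0$ is countable, $\P(f+h\in\mathcal U)>0$ for some deterministic $h\in\mathcal H_0$. The Cameron--Martin theorem gives $\P(f\in\mathcal U)>0$, and ergodicity gives $\P(f\in\mathcal U)=1$. As $\ell$ and $\eps$ are arbitrary, (i) follows. This last argument is that of Newman and Schulman \cite{NS}, with a shift in place of finite energy as in \cite{Sev24}.

\emph{Step 3.} By (P2), each point of $P_{k_0}$ is connected in $\{f>u\}$ to every $P_k$, so it lies in $\{f>u\}_\infty$. By (i) at level $u$, the finitely many members of $\cM_{z_{k_0}}$ are connected to each other in a bounded part of $\{f>u-\eps\}$. For large $n$, (P1) and (P2) connect every path in $\{f>\ell\}\cap\Lambda_n$ of diameter at least $n/10$ to one of these members, within $\{f>u\}\cap\Lambda_{2n}$. Thus $\Uniq_n(\ell,2\eps)$ holds for large $n$, which proves (ii).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:sharp}--\ref{thm:volume}}
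\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We use a second marking, with $u=\ell-\eps$. Consider the components of $\{g>u\}\cap\Lambda_{30L}$ that contain a path in $\{g>\ell\}\cap\Lambda_{4L}$ from $\Lambda_L$ to $\partial\Lambda_{4L}$. If there is exactly one, let it be the only member of $\cM(g)$. Otherwise let $\cM(g)$ be empty.

Put $w=\min\{\eps/4,(\ell_c-\ell)/2,1/2\}$. We have $f\notin\cB^w$ if $\Uniq_{10L}(\ell-w,\eps-2w)$ holds and each cube $\Lambda_L(Lz)$ with $|z|\le1$ meets $\{f>\ell+w\}_\infty$. By Proposition~\ref{prop:qual} and ergodicity, this has probability tending to $1$ as $L\to\infty$. So the marking is admissible for some $L$, which we fix.

Almost surely $\{f>\ell\}$ has an unbounded component. By (P1) and (P2) with large $R$, it follows that for every $z\in\cI$ the family $\cM_z$ has exactly one member, and that this member lies in $\{f>u\}_\infty$. For large $n$, (P1) and (P2) now show that (i) and (iii) hold on $\cE_{\lceil n/L\rceil}$. On $\cE_{\lceil n/(2L)\rceil}$ the cube $\Lambda_n$ meets $\{f>\ell-\eps\}_\infty$. Applying this with $\ell+\eps<\ell_c$ in place of $\ell$ gives (ii). We may take $\gamma=\gamma_0/2$.
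\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Almost surely $\{f>\ell'\}_\infty\ne\emptyset$ for all rational $\ell'<\ell_c$, and Proposition~\ref{prop:qual}(i) holds for all rational parameters. This gives the first claim. If $\theta$ is continuous at $\ell$, then almost surely every point of $\mathbb Q^d\cap\{f>\ell\}_\infty$ lies in $\{f>\ell'\}_\infty$ for some $\ell'>\ell$. Components are open, so every unbounded component is stable. Finally, the monotone function $\theta$ has at most countably many discontinuities.
\end{proof}

We shall use Gaussian concentration \cite{Led} in the following form. If $|F(g+h)-F(g)|\le\lambda\|h\|_{\mathcal H}$ for all $g$ and all $h\in\mathcal H$, then $\Var F(f)\le\lambda^2$ and $\P(|F(f)-\E F(f)|\ge t)\le2e^{-t^2/(2\lambda^2)}$. Moreover, for any points $x_1,\dots,x_k$, the reproducing property gives
\begin{equation}\label{eq:rk}
\frac1k\sum_i|h(x_i)|\le\|h\|_{\mathcal H}\Big(\frac1{k^2}\sum_{i,j}|K(x_i-x_j)|\Big)^{1/2}.
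\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $r=\sqrt n$, and let $V_u$ be the set of $x\in\Lambda_n$ connected to $\partial\Lambda_r(x)$ in $\{f>u\}$. Put
\[
F_a=\frac1{\eps|\Lambda_n|}\int_a^{a+\eps}|V_u|\,du .
\]
Then $\E F_a\to\eps^{-1}\int_a^{a+\eps}\theta$. Adding $h$ to $f$ changes $F_a$ by at most $\eps^{-1}$ times the average of $\sup_{\Lambda_r(x)}|h|$ over $x\in\Lambda_n$. By \eqref{eq:rk} and (A1), this average is at most $Cn^{-\alpha/4}\|h\|_{\mathcal H}$. Fix $\eps$ small, with $\ell+\eps<\ell_c$. By continuity of $\theta$ at $\ell$ and Gaussian concentration, with probability at least $1-Ce^{-cn^{\alpha/2}}$,
\[
(\theta(\ell)-\delta/3)|\Lambda_n|\le|V_{\ell+\eps}|\le|V_\ell|\le(\theta(\ell)+\delta/3)|\Lambda_n|.
\]
By Theorem~\ref{thm:sharp} and a union bound, we may also assume that for each $z\in r\Z^d\cap\Lambda_n$ the translate by $z$ of $\Uniq_{10r}(\ell+\eps,\eps)$ holds, and $\Lambda_r(z)$ meets $\{f>\ell+\eps\}_\infty$. Then $V_{\ell+\eps}\cap\Lambda_{n-30r}$ lies in one component of $\{f>\ell\}\cap\Lambda_n$, which is contained in $\{f>\ell\}_\infty$. On the other hand, $V_\ell$ contains $\{f>\ell\}_\infty\cap\Lambda_n$ and every component of $\{f>\ell\}\cap\Lambda_n$ of diameter greater than $2r$. Both claims follow.
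\end{proof}

\section{Proofs of the auxiliary lemmas}\label{sec:lemmas}

\subsection{Proofs of Lemmas~\ref{lem:compare} and~\ref{lem:conc}}
The first proof iterates the smooth-maximum argument of \cite{Cha,CCK}; see also \cite{PT}. The second is a superconcentration argument of the kind used in \cite{Tan,MRV}. Here the gradient is spread out by the average over translations.

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Replace each maximum in $F$ by $S=\beta^{-1}\log\sum_ie^{\beta F_i}$, where $\beta=4\eps^{-1}D\log M$. The resulting function $\tilde F$ satisfies $|\tilde F-F|\le\eps/4$. For a probability vector $(p_i)$ we have
\[
\nabla S=\sum_ip_i\nabla F_i,\qquad \nabla^2S=\sum_ip_i\nabla^2F_i+\beta\Big(\sum_ip_i\nabla F_i\otimes\nabla F_i-\nabla S\otimes\nabla S\Big).
\]
By induction, $\|\nabla\tilde F\|_1\le1$ and $\|\nabla^2\tilde F\|_1\le2\beta D$, where $\|\cdot\|_1$ is the sum of the absolute values of the entries.

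Let $\chi:\R\to[0,1]$ vanish below $s-3\eps/4$ and equal $1$ above $s-\eps/4$, with $|\chi'|\le C/\eps$ and $|\chi''|\le C/\eps^2$. Gaussian interpolation gives
\[
|\E\chi(\tilde F(X))-\E\chi(\tilde F(Y))|\le\tfrac\kappa2\sup\|\nabla^2(\chi\circ\tilde F)\|_1\le C\kappa\eps^{-2}D^2\log M .
\]
It remains to note that $\mathbf 1_{\{F>s\}}\le\chi\circ\tilde F\le\mathbf 1_{\{F>s-\eps\}}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Multiply $G$ by $w$. By composing $G$ with multilinear interpolation from $2^{-j}\Z^d$ and mollifying, we may assume that $G$ is a smooth function of finitely many values of the field, with $\|\nabla G\|_1\le1$.

Tile $\R^d$ by cubes $Q$ of side $\sqrt k$, and put $\nu_Q=\sum_{x\in Q}|\partial_xF|$. Then $\sum_Q\nu_Q\le1$. A point lies in at most $Ck^{d/2}$ of the translates $Q-v$, so stationarity gives $\E\nu_Q\le Ck^{-d/2}$.

Let $f^s=sf+\sqrt{1-s^2}f'$, where $f'$ is an independent copy of $f$. Let $Z_Q=e^{\lambda F/2}\nu_Q$ with $\lambda\in\R$. The Gaussian covariance formula and (A1) give
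\[
\Var(e^{\lambda F/2})\le C\lambda^2k^{-\alpha/2}\,\E e^{\lambda F}+\lambda^2\int_0^1\sum_{Q\sim Q'}\E[Z_Q(f)Z_{Q'}(f^s)]\,ds,
\]
where $Q\sim Q'$ means that the cubes touch or coincide. By hypercontractivity, the sum is at most $3^d\sum_Q\|Z_Q\|_{1+s}^2$. By H\"older's inequality and $\nu_Q\le1$,
\[
\|Z_Q\|_{1+s}^2\le\E[e^{\lambda F}\nu_Q]\,(\E\nu_Q)^{(1-s)/(1+s)} .
\]
Therefore $\Var(e^{\lambda F/2})\le C\lambda^2\,\E e^{\lambda F}/\log k$. Iterating this with $\lambda/2,\lambda/4,\dots$, as in \cite[Section~3.1]{Led}, gives $\E e^{\lambda(F-\E F)}\le3$ for $|\lambda|\le c\sqrt{\log k}$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:renorm}}
We use the binary-tree description of long paths from \cite{Szn,Rath}, and apply concentration to the maximum over all trees.

\emph{Step 1: bad paths are short.} Fix an integer $M\ge400$ with $M^\alpha\ge4$. For $z\in\Z^d$ let
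\[
F_0(z)=\big(1-\dist(f(Lz+\cdot),\cB)/w\big)_+ .
\]
For $k\ge1$ and $z\in M^k\Z^d$, let $F_k(z)$ be the maximum of $\frac12(F_{k-1}(z_1)+F_{k-1}(z_2))$ over all $z_1,z_2\in M^{k-1}\Z^d\cap\Lambda_{3M^k}(z)$ with $|z_1-z_2|\ge M^k/2$. If a path of bad sites starts in $\Lambda_{M^k}(z)$ and leaves $\Lambda_{2M^k}(z)$, then $F_k(z)=1$. This follows by induction, taking $z_1$ nearest to the start of the path and $z_2$ nearest to its first exit point.

The function $F_k=F_k(0)$ is a maximum of averages of $2^k$ terms $F_0(z_i)$, indexed by the leaves of a binary tree. Each term is $1/w$-Lipschitz in the uniform norm on $\Lambda_{40L}(Lz_i)$. Two leaves whose branches separate at height $j$ give cubes at distance at least $M^j/4$. Since $\sum_j2^jM^{-\alpha j}<\infty$, inequality \eqref{eq:rk} shows that $F_k$ is Lipschitz along $\mathcal H$ with constant $\lambda_k=C2^{-k/2}/w$. In this step $C$ does not depend on $L$ or $w$.

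Each $F_k$ is a maximum over boundedly many pairs, so
\[
\E F_k\le C\,\E F_{k-1}\qquad\text{and}\qquad \E F_k\le\E F_{k-1}+C\lambda_{k-1}.
\]
Choose $k_1\le C\log(1/w)$ such that the increments in the second bound sum to at most $1/4$ over $k>k_1$. Since $\E F_0\le w^{C_0}$, the first bound gives $\E F_k\le1/4$ for $k\le k_1$ when $C_0$ is large. Thus $\E F_k\le1/2$ for all $k$, and $\P(F_k=1)\le2\exp(-cw^22^k)$. Consequently the cluster of bad sites containing $0$ has diameter at least $D$ with probability at most $C\exp(-cw^2D^{\gamma_1})$, where $\gamma_1=\log2/\log M$.

\emph{Step 2: geometry.} Almost surely all bad clusters are finite. The \emph{filling} of a bad cluster is its union with the finite components of its complement. It has the same diameter as the cluster. The sites outside the filling and adjacent to it are good, and they form a connected set \cite{Tim}, which we call the boundary of the filling.

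Let $\cI$ be the complement of the union of all fillings. Let $\cE_R$ be the event that every filling meeting $\Lambda_R$ has diameter at most $\sqrt R$. A filling of diameter $D$ that meets $\Lambda_R$ lies in $\Lambda_{R+D}$. So a union bound gives the stated estimate with $\gamma_0=\gamma_1/3$.

For (a), suppose the path is covered by fillings, and take a filling meeting it that is maximal for inclusion. The path leaves this filling, so it contains a good site $v$ of its boundary. Then $v$ lies in a finite component of the complement of another bad cluster. The first cluster is adjacent to $v$ and lies in the same component. This contradicts maximality.

For (b), take a bad cluster met by $\pi$. Replace the part of the path between its first and last visits to the filling by a path in the boundary. Only good sites are added, so after finitely many such replacements all sites are good. \qed

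\subsection{Proof of Lemma~\ref{lem:marking}}
We construct a marking with $u>\ell-4\eps$, which suffices. Let $n$ be large. Take $m$ and $\eta$ from Lemma~\ref{lem:dense} applied at level $\ell-\eps$, and put
\[
\delta=\eta^3,\qquad\xi=\eta^7,\qquad J=\lceil\eta^{-10}\rceil,\qquad w=\eps/(4J).
\]
For cubes $X\subset D$ and a component $\cC$ of $\{g>u\}\cap D$, let $d_\cC(X)=|\cC\cap X|/|X|$. Define
\[
\Phi_\varphi(X;u,D)=\sum_\cC\varphi(d_\cC(X))\in[0,1].
\]
Here $\varphi$ is either $t^2$ or one of the functions $\varphi_s(t)=(t-s)_+$ with $s\in2\delta\Z\cap[\eta/4,2\eta]$. There are at most $1/\delta$ such functions. Each is convex and $2$-Lipschitz on $[0,1]$, and vanishes at $0$. Hence:
\begin{itemize}
\item $\Phi_\varphi$ increases when $u$ decreases, when $g$ increases, or when $D$ increases;
\item $\Phi_\varphi(X)$ is at most the average of $\Phi_\varphi$ over a partition of $X$ into equal cubes;
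\item shifting $X$ by $\xi$ times its side changes $\Phi_\varphi$ by at most $C\xi$.
\end{itemize}

\emph{Step 1: a scale at which $\Phi_\varphi$ is nearly constant.} For $0\le j\le J$ put $u_j=\ell-3\eps-4jw$ and $R_j=10n+10jm$. Let $E_\varphi(j)$ be the expectation of $\Phi_\varphi(X;u_j,\Lambda_{R_j})$ for the field $f$, where $X$ is the centred cube of side $3^{-j}m$. By the first two properties and stationarity, $E_\varphi(j)$ is nondecreasing in $j$. So there is $j<J$ with $E_\varphi(j+1)-E_\varphi(j)\le\xi$ for all $\varphi$. Fix such a $j$, and set
\[
E_\varphi=E_\varphi(j),\qquad\rho=3^{-j-1}m,\qquad u=u_j-2w,\qquad R=R_j+5m\le11n.
\]
Let $X_z$ and $X_z^+$ be the cubes centred at $z$ with sides $\rho$ and $3\rho$.

Apply Lemma~\ref{lem:conc}, with $k=\lfloor\xi\rho\rfloor$ and $t=\xi$, to the two functionals
\[
\frac1w\int_{u_j-w}^{u_j}\Phi_\varphi(X_z^+;v,\Lambda_{R_j}(z))\,dv,\qquad \frac1w\int_{u_{j+1}}^{u_{j+1}+w}\Phi_\varphi(X_z;v,\Lambda_{R_{j+1}}(z))\,dv .
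\]
They are $1/w$-Lipschitz by monotonicity. With the first and third properties we obtain, for the field $f$,
\begin{equation}\label{eq:sandwich}
\Phi_\varphi(X_z^+;u+w,\Lambda_{R-4m}(z))\ge E_\varphi-C\xi,\qquad \Phi_\varphi(X_z;u-w,\Lambda_{R+4m}(z))\le E_\varphi+C\xi,
\end{equation}
except with probability $C\exp(-c\xi w\sqrt{\log n})$. The number of pairs $(\varphi,z)$ with $z\in\rho\Z^d\cap\Lambda_{5n}$ is at most $\exp((\log\log n)^C)$. So with probability at least $1-2/\log n$, both \eqref{eq:sandwich} for all these pairs and the event of Lemma~\ref{lem:dense} hold.

Assume this from now on, and let $g$ be any continuous function with $\|g-f\|_\infty<w$. Let $z\in\rho\Z^d\cap\Lambda_{4n}$, and let $D$ be a cube with $\Lambda_{R-m}(z)\subset D\subset\Lambda_{R+m}(z)$. By \eqref{eq:sandwich} and the first two properties we have, for $g$,
\begin{equation}\label{eq:const}
|\Phi_\varphi(X;u,D)-E_\varphi|\le C\xi\quad\text{for $X=X_z^+$ and for each of its $3^d$ subcubes $X=X_{z'}$.}
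\end{equation}

\emph{Step 2: a gap in the densities.} Write $E_s=E_{\varphi_s}$. At most $1/s$ components have density above $s$, so $0\le E_s-E_{s+2\delta}\le8\delta/\eta$. There are at least $\eta/(8\delta)$ points in $2\delta\Z\cap[\eta/2,\eta]$. By telescoping, one of them, say $s$, satisfies
\[
E_{s-2\delta}-2E_s+E_{s+2\delta}\le64\delta^2/\eta^2\le\delta/2 .
\]
The function $\varphi_{s-2\delta}-2\varphi_s+\varphi_{s+2\delta}$ is nonnegative, and is at least $\delta$ on $[s-\delta,s+\delta]$. By \eqref{eq:const}, no component of $\{g>u\}\cap\Lambda_R(z)$ has $d_\cC(X_z)\in[s-\delta,s+\delta]$. Call such a component \emph{marked at $z$} if $d_\cC(X_z)\ge s$.

\emph{Step 3: continuation.} Let $\cC$ be marked at $z$, and let $z'\in\rho\Z^d\cap\Lambda_{4n}$ satisfy $|z'-z|=\rho$. Let $\tilde\cC\supset\cC$ be the corresponding component in $D=\Lambda_{R+m}(z)$. For $\varphi=t^2$, the average of $\Phi_\varphi$ over the subcubes of $X_z^+$ exceeds $\Phi_\varphi(X_z^+)$ by
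\[
3^{-d}\sum_{X_{z''}\subset X_z^+}\ \sum_{\cC'}\big(d_{\cC'}(X_{z''})-d_{\cC'}(X_z^+)\big)^2 .
\]
By \eqref{eq:const} this is at most $C\xi$. Hence $\tilde d=d_{\tilde\cC}(X_{z'})\ge s-C\sqrt\xi$.

The set $\tilde\cC\cap\Lambda_R(z')$ splits into components of $\{g>u\}\cap\Lambda_R(z')$, whose densities $d_i$ in $X_{z'}$ sum to $\tilde d$. Comparing \eqref{eq:const} for $D$ and for $\Lambda_R(z')$ gives
\[
\tilde d\,(\tilde d-\max_id_i)\le\tilde d^2-\sum_id_i^2\le C\xi .
\]
So $\max_id_i\ge s-C\sqrt\xi-C\xi/\eta\ge s-\delta$, and Step~2 improves this to $\max_id_i>s$. Thus $\cC$ is connected in $\{g>u\}\cap\Lambda_{16n}$ to a component marked at $z'$.

\emph{Step 4.} Let $L\in[n/2,n]$ be a multiple of $\rho$, and let $\cM$ consist of the components marked at $0$. There are at most $1/s$ of them. Iterating Step~3 proves (G2) at the origin for $g$.

A path as in (G1) lies in $\{f>\ell-\eps\}$ and crosses from $\Lambda_n$ to $\partial\Lambda_{2n}$. By Lemma~\ref{lem:dense}, it is attached to a connected subset of $\{f>\ell-2\eps\}\cap\Lambda_{4n}$ with density at least $\eta$ in some $X_z$, $z\in\rho\Z^d\cap\Lambda_{4n}$. This subset lies in $\{g>u\}\cap\Lambda_R(z)$, hence in a component marked at $z$. Step~3 now gives (G1). Therefore $\P(f\in\cB^w)\le2/\log n$, which is at most $w^{C_0}$ for large $n$. \qed

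\subsection{Proof of Lemma~\ref{lem:runge}}
In the spherical case the argument is a variant of Rellich's theorem in a cone; compare \cite{Hor,BFHT}.

Since $K$ is bounded and uniformly continuous, it suffices to show that the translates of $K$ span a dense subspace of $C_0(\Gamma)$. We may assume $\Gamma\subset\mathcal K$. By the Hahn--Banach theorem, we must show that a finite signed measure $\mu$ on $\Gamma$ with $K*\mu=0$ is zero. Put $\hat\mu(\zeta)=\int e^{i\zeta\cdot y}\,d\mu(y)$. Integrating $K*\mu$ against $\mu$ shows that $\hat\mu$ vanishes on the support of the spectral measure.

Suppose that this support has positive measure. Choose a basis $v_1,\dots,v_d$ with $v_i\cdot y\ge0$ on $\mathcal K$. Each function $t\mapsto\hat\mu(\zeta+tv_i)$ is bounded and holomorphic in the upper half-plane, and continuous up to the boundary. So it vanishes identically if it vanishes on a set of reals of positive measure. The zero set of $\hat\mu$ is therefore invariant, up to null sets, under translations along each $v_i$. It has full measure, and $\mu=0$.

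Suppose now that the support contains a sphere. After multiplying $\mu$ by a character and dilating, we have a complex measure whose transform vanishes on the unit sphere. For a unit vector $e\in\R^{d-1}$ let $\zeta(\omega)=(\sin\omega,e\cos\omega)$. If $\omega=p+iq$ with $|p|\le\pi/4$ and $q\ge0$, then
\[
\operatorname{Im}\zeta(\omega)\cdot y=(y_1\cos p-e\cdot y'\sin p)\sinh q\ge0,\qquad y\in\mathcal K .
\]
So $\hat\mu(\zeta(\omega))$ is continuous on this half-strip, holomorphic inside it, and zero for $q=0$. By the reflection principle it vanishes identically. Taking $p=0$, and using the real sphere when $\|\xi\|_2\le1$, we obtain
\[
\hat\mu(k(\xi),\xi)=0\quad\text{for all }\xi\in\R^{d-1},\qquad k(\xi)=\sqrt{1-\|\xi\|_2^2}\in[0,1]\cup i(0,\infty).
\]
The outgoing fundamental solution $G$ of $-\Delta-1$ is locally integrable and bounded at infinity. For $x_1>0$ it is given by Weyl's formula
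\[
G(x)=\frac{i}{2(2\pi)^{d-1}}\int_{\R^{d-1}}e^{i(k(\xi)x_1+\xi\cdot x')}\frac{d\xi}{k(\xi)},
\]
which converges absolutely. By Fubini's theorem, the locally integrable function $U(x)=\int G(y-x)\,d\mu(y)$ vanishes for $x_1<0$. It solves $\Delta U+U=0$ off $\Gamma$, so it is real analytic there. Since $d\ge3$, the complement of $\Gamma$ is connected, and so $U=0$ off $\Gamma$. As $\Gamma$ is a null set, $\mu=-(\Delta+1)U=0$. \qed

\section{Density of long components}\label{sec:dense}
It remains to prove Lemma~\ref{lem:dense}. We may assume $\eps<1$. In this section $n$ is a large integer and
\[
N=\log n,\qquad b=\lceil N^{10/\alpha}\rceil,\qquad a=1/\lceil N^3\rceil,\qquad\eta_1=(\log N)^{-2}.
\]
A \emph{patch} is a cube of $m^d$ integer points contained in $\Lambda_{5n/2}$. We first prove density at the resolution $b$.

\begin{lemma}\label{lem:coarse}
Fix $\ell$ and $\eps$. For large $n$, the following holds with probability at least $1-N^{-6}$. Every path in $\{f>\ell\}\cap\Lambda_{2n}$ from $\Lambda_n$ to $\partial\Lambda_{2n}$ lies in a component of $\{f>\ell-\eps\}\cap\Lambda_{3n}$ that comes within distance $3b$ of at least $\eta_1m^d/8$ points of some patch.
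\end{lemma}

\subsection{A finite-range model}
For a box $D\subset\Lambda_{3n}$ and a field $g$, let $T_D(x,Y)$ be the maximum, over lattice paths in $a\Z^d\cap D$ from $x$ to $Y$, of the minimum of $g$ along the path. We set $T_D(x,\emptyset)=-\infty$. Allowing only paths of at most $2^k$ steps gives quantities that satisfy
\[
T^{(k+1)}(x,y)=\max_z\min\{T^{(k)}(x,z),T^{(k)}(z,y)\}.
\]
So $T_D(x,Y)$ is a circuit of depth $CN$ and fan-in $n^C$. The same holds for the $k$-th largest of $n^C$ such quantities. Indeed, the $k$-th largest term in the union of two decreasing lists $(p_i)$ and $(q_j)$ is $\max_{i+j=k}\min\{p_i,q_j\}$, where $p_0$ and $q_0$ are omitted. For all these circuits, the error in Lemma~\ref{lem:compare} is at most $C\kappa N^3$.

Let $Q=[0,b)^d$. Let $g_y$, $y\in b\Z^d$, be independent centred Gaussian fields with covariances
\[
K(z-z')\,b^{-d}\,|(y+Q)\cap(z+Q)\cap(z'+Q)| .
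\]
This is a product of two positive semidefinite kernels. We have $g_y(z)=0$ unless $|z-y|<b$. The sum $g=\sum_yg_y$ is stationary, with covariance
\[
K_b(z)=K(z)\prod_i(1-|z_i|/b)_+ .
\]
This kernel is $C$-Lipschitz and vanishes outside $\Lambda_b$, and $\|K-K_b\|_\infty\le CN^{-10}$ by (A1). We evaluate $g$ at only finitely many points, where its values are almost surely distinct. Put $\cF_t=\sigma(g_y:y_1\le t)$.

Fix a lattice point $x\in\Lambda_n$. Call $x$ \emph{thick in $D$ at level $v$} if $T_D(x,\Lambda_{3b}(z))>v$ for at least $\eta_1m^d/8$ points $z$ of some patch. Let $H=n/N^5$ and $n\le t_0\le2n-4H$, and put
\[
D=\Lambda_{2n}\cap\{z_1\le t_0+2H\},\qquad D^+=\Lambda_{3n}\cap\{z_1\le t_0+3H\}.
\]
Let $Y_0$ be the set of lattice points of $D$ with the largest first coordinate.

\begin{lemma}\label{lem:slab}
For the field $g$ and large $n$, almost surely
\[
\P\big(T_D(x,Y_0)\le\ell,\text{ or $x$ is thick in $D^+$ at level }\ell-4\eps\ \big|\ \cF_{t_0}\big)\ge N^{-3}.
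\]
\end{lemma}

\subsection{A consequence of the OSSS inequality}
The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, in its form for metric-valued functions, reads as follows. Let $\tau$ be a bounded function of finitely many independent variables. Suppose that $\tau$ is computed by an algorithm that reveals them one at a time, and reveals the $i$-th with probability $\delta_i$. Then
\begin{equation}\label{eq:osss}
\E|\tau-\tau'|\le\sum_i\delta_i\,\E|\tau-\tau^{(i)}|,
\end{equation}
where $\tau'$ is an independent copy of $\tau$ and $\tau^{(i)}$ is obtained by resampling the $i$-th variable. Its use in percolation goes back to \cite{DRT}, and its combination with a random target set to \cite{Hut}.

For $t\ge t_0$, define the $\cF_t$-measurable event
\[
\cA_t(v,s,\eta)=\big\{\exists y\in b\Z^d:\ y_1\ge t+s,\ \P(T_D(x,\Lambda_{2b}(y))>v\mid\cF_t)\ge\eta\big\}.
\]
On this event one can name a small cube, far ahead of the revealed region, that the component of $x$ hits with probability at least $\eta$. The next lemma says that off this event thresholds are concentrated. Write $\Delta_t(\tau)=\E[|\tau-\tau'|\mid\cF_t]$, where $\tau'$ is a conditionally independent copy of $\tau$.

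\begin{lemma}\label{lem:osss}
Let $t_1\ge t_0$, $10b\le s\le h/2$ and $0<\delta\le1$, and let $\P_1=\P(\cdot\mid\cF_{t_1})$. Let $Y$ be a set of lattice points of $D\cap\{z_1\ge t_1+3h/2\}$, selected independently of each other and of $g$ under $\P_1$. Deterministic sets are allowed. Put $\tau=\min\{(T_D(x,Y)-v)_+,\delta\}$. Then
\[
\frac1h\int_{t_1}^{t_1+h}\E_1\big[\Delta_t(\tau);\ \cA_t(v,s,\eta)^c\big]\,dt\le C\Big(\eta+\frac sh\Big)\P_1(\tau>0).
\]
\end{lemma}

\begin{proof}
Condition on $\cF_t$. The remaining variables are the $g_y$ with $y_1>t$ and the indicators of the events $z\in Y$. We compute $\tau$ by exploring the lattice component of $x$ in $\{g>v\}\cap D$ and revealing which of its points lie in $Y$. Off $\cA_t(v,s,\eta)$, each indicator and each $g_y$ with $y_1\ge t+s$ is revealed with probability at most $\eta$.

Removing a point from $Y$ decreases $\tau$ for at most one point. So the terms $\E[|\tau-\tau^{(i)}|\mid\cF_t]$ for the indicators sum to at most $2\P(\tau>0\mid\cF_t)$.

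To resample $g_y$, replace it by $g_y\cos\omega+g_y'\sin\omega$ for $0\le\omega\le\pi/2$. Let $S$ be the lattice point at which the field equals $T_D(x,Y)$. The derivative of $\tau$ in $\omega$ vanishes unless $\tau>0$. In that case its modulus is at most that of $-g_y\sin\omega+g_y'\cos\omega$ at $S$. This last field is independent of the interpolated field, has variance at most $1$, and vanishes outside $\Lambda_b(y)$. Hence
\[
\E[|\tau-\tau^{(y)}|\mid\cF_t]\le\tfrac\pi2\,\P(S\in\Lambda_b(y),\ \tau>0\mid\cF_t).
\]
Thus, off $\cA_t(v,s,\eta)$, inequality \eqref{eq:osss} gives
\[
\Delta_t(\tau)\le C\eta\,\P(\tau>0\mid\cF_t)+C\,\P(t-b\le S_1\le t+s+b,\ \tau>0\mid\cF_t).
\]
Take expectations and average over $t$, noting that $S$ does not depend on $t$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:slab}}
Write $\P_0=\P(\cdot\mid\cF_{t_0})$. We may assume $\P_0(T_D(x,Y_0)>\ell)\ge1/2$.

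\emph{Step 1: a cube that is hit with probability $N^{-2}$.} Let $Y_k$ contain each point of $Y_0$ independently with probability $2^{-k}$. Let $\tau_k=\tau(Y_k)$ be as in Lemma~\ref{lem:osss}, with $v=\ell-\eps$ and $\delta=\eps$. Fair coins split $Y_k$ into two sets $Y'$ and $Y''$, each distributed as $Y_{k+1}$, and $\tau_k=\max\{\tau(Y'),\tau(Y'')\}$. By the triangle inequality,
\[
\E[\tau_k\mid\cF_t]-\E[\tau_{k+1}\mid\cF_t]=\tfrac12\E[|\tau(Y')-\tau(Y'')|\mid\cF_t]\le\Delta_t(\tau_{k+1}).
\]
For some $k\le CN$, the set $Y_k$ is empty with probability at least $1-1/n$. Sum up to this $k$, and apply Lemma~\ref{lem:osss} with $t_1=t_0$, $h=H$, $s=H/N^2$ and $\eta=N^{-2}$. This gives
\[
\frac\eps H\int_{t_0}^{t_0+H}\P_0\big(T_D(x,Y_0)>\ell,\ \cA_t(\ell-\eps,s,N^{-2})^c\big)\,dt\le\frac CN .
\]
Hence there is $t_1\ge t_0$ with $\P_0(\cA_{t_1}(\ell-\eps,s,N^{-2}))\ge1/4$.

\emph{Step 2: a cube that is hit with probability $\eta_1$.} Condition on $\cF_{t_1}$, and suppose that $\cA_{t_1}(\ell-\eps,s,N^{-2})$ holds, with witness $y$. Let $Y$ be the set of lattice points of $D\cap\Lambda_{2b}(y)$. Put
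\[
h'=s/2,\quad s'=h'/N,\quad k=\lceil3\log_2N\rceil,\quad\delta=\eps/k,\quad v_i=\ell-\eps-i\delta .
\]
Let $p_i=\P_1(T_D(x,Y)>v_i)$, so that $p_0\ge N^{-2}$. Let $\cA'_t=\cA_t(\ell-2\eps,s',\eta_1)$, and let $\bar p$ be the average of $\P_1(\cA'_t)$ over $t\in[t_1,t_1+h']$.

For $i<k$ define $\tau$ with $v=v_{i+1}$. Off $\cA'_t$ we have $\P(\tau=0\mid\cF_t)\ge1/2$, because $y_1\ge t+s'$. Therefore $\Delta_t(\tau)\ge\delta\,\P(T_D(x,Y)>v_i\mid\cF_t)$ off $\cA'_t$. Lemma~\ref{lem:osss} gives
\[
\delta(p_i-\bar p)\le C(\eta_1+1/N)\,p_{i+1}.
\]
Since $\eta_1/\delta\to0$, we get $p_{i+1}\ge4(p_i-\bar p)$ for large $n$. If $\bar p<N^{-2}/2$, then $p_{i+1}\ge2p_i$ for all $i<k$, and so $p_k\ge N$, which is impossible. Hence there is $t_2\ge t_1$ with $\P_1(\cA'_{t_2})\ge N^{-2}/2$.

\emph{Step 3: moving the cube.} Condition on $\cF_{t_2}$, and suppose that $\cA'_{t_2}$ holds. Let $y$ now denote its witness. Take a $4/s'$-Lipschitz function $\psi$ with values in $[0,1]$ that equals $1$ on $\Lambda_{s'/4}(y)$ and $0$ outside $\Lambda_{s'/2}(y)$. For $e\in\Z^d\cap[0,m)^d$, define the deformation
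\[
\phi(z)=z+\psi(z)e .
\]
We compare $g$ and $g\circ\phi$ on the lattice points of $D$. Since $s'=n/(2N^8)$, the points moved by $\phi$ and their images have first coordinate greater than $t_2+2b$. The revealed fields vanish there, so the two vectors have the same conditional mean.

Their conditional covariances at $z,z'$ agree unless one of the two points is moved. In that case they are $K_b(z-z')$ and $K_b(\phi(z)-\phi(z'))$. Both vanish if $|z-z'|>2b$, and otherwise they differ by at most $Cbm/s'\le CN^{-4}$. The error in Lemma~\ref{lem:compare} is thus at most $C/N$. So with conditional probability at least $\eta_1/2$, there is a lattice path in $D$ from $x$ to $\Lambda_{2b}(y)$ on which $g\circ\phi>\ell-3\eps$.

The image of this path starts at $x$, has steps of length at most $2a$, and ends in $\Lambda_{2b}(y+e)$. We turn it into a lattice path in $D^+$ by using lattice points within distance $4a$ of the images of moved points. The corresponding increments of $g$ are independent of $\cF_{t_2}$ and have variance at most $Ca$. So all of them are at most $\eps$ in modulus, except with probability $n^Ce^{-cN^3}$. Hence
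\[
\P\big(T_{D^+}(x,\Lambda_{3b}(y+e))>\ell-4\eps\ \big|\ \cF_{t_2}\big)\ge\eta_1/4 .
\]
The fraction of vectors $e$ for which this event holds has conditional mean at least $\eta_1/4$. It is therefore at least $\eta_1/8$ with conditional probability at least $\eta_1/8$, and then $x$ is thick.

The three steps show that $x$ is thick with $\P_0$-probability at least $\frac14\cdot\frac{N^{-2}}2\cdot\frac{\eta_1}8\ge N^{-3}$. \qed

\subsection{Proofs of Lemmas~\ref{lem:coarse} and~\ref{lem:dense}}
\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
The event in Lemma~\ref{lem:slab} is $\cF_{t_0+4H}$-measurable. Apply that lemma successively with $t_0=n,n+4H,\dots$. For the field $g$, the probability that $T_{\Lambda_{2n}}(x,\{z_1=2n\})>\ell$ while $x$ is not thick in $\Lambda_{3n}$ at level $\ell-4\eps$ is then at most
\[
(1-N^{-3})^{\lfloor N^5/4\rfloor}\le e^{-cN^2}.
\]
The other faces are treated in the same way, after reflecting and permuting the coordinates.

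Let $T^*(x)$ be the maximum, over all patches, of the $\lceil\eta_1m^d/8\rceil$-th largest value of $T_{\Lambda_{3n}}(x,\Lambda_{3b}(z))$ for $z$ in the patch. Define
\[
F=\max_{x\in a\Z^d\cap\Lambda_n}\min\big\{T_{\Lambda_{2n}}(x,\partial\Lambda_{2n})-\ell,\ \ell-4\eps-T^*(x)\big\}.
\]
A union bound gives $\P(F(g)>0)\le1/n$. Since $F$ is a circuit of depth $CN$ and fan-in $n^C$, Lemma~\ref{lem:compare} gives $\P(F(f)>\eps)\le CN^{-7}$.

Suppose that $F(f)\le\eps$ and that $|\nabla f|\le N$ on $\Lambda_{4n}$; the latter is likely by \eqref{eq:grad}. A crossing path in $\{f>\ell+2\eps\}$ rounds to a lattice path on which $f>\ell+\eps$. Its starting point $x$ therefore has $T^*(x)\ge\ell-5\eps$. The lattice paths that realise this bound give polygonal paths in $\{f>\ell-6\eps\}\cap\Lambda_{3n}$. The lemma follows after renaming $\ell$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
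We apply Lemma~\ref{lem:coarse} a second time, at the scale $r=3b$. Let $\cB_1$ be the set of $g\in C(\R^d)$ for which some path in $\{g>\ell-\eps\}\cap\Lambda_{2r}$ from $\Lambda_r$ to $\partial\Lambda_{2r}$ lies in a component of $\{g>\ell-5\eps\}\cap\Lambda_{4r}$ of volume less than $r^d(\log r)^{-A_1}$. Here $A_1$ is a large constant.

Suppose that $f$ satisfies the conclusion of Lemma~\ref{lem:coarse} at scale $r$ and level $\ell-2\eps$, and that $|\nabla f|\le\log r$ on $\Lambda_{4r}$. Then each crossing path in $\{f>\ell-2\eps\}$ lies in a component of $\{f>\ell-3\eps\}\cap\Lambda_{3r}$ that contains at least $r^d(\log r)^{-C}$ points at mutual distance at least $1$. The balls of radius $c/\log r$ around these points lie in $\{f>\ell-4\eps\}$. So $f\notin\cB_1^\eps$ if $A_1$ is large. By Lemma~\ref{lem:coarse} and \eqref{eq:grad},
\[
\P(f\in\cB_1^\eps)\le2(\log r)^{-6}\le(\log N)^{-6}.
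\]

Call $z\in\Z^d$ \emph{thin} if $f(z+\cdot)\in\cB_1$. Apply Lemma~\ref{lem:conc} to $G=(1-\dist(\cdot,\cB_1)/\eps)_+$, with $k=m$ and $t=(\log N)^{-4}$, in each of the $N^C$ cubes of the grid $m\Z^d$ that meet $\Lambda_{3n}$. With probability at least $1-N^{-6}$, every patch then contains at most $C(\log N)^{-4}m^d\le\eta_1m^d/16$ thin points.

Assume this and the event of Lemma~\ref{lem:coarse} at scale $n$. Given a crossing path, let $\cC_0$ be its component in $\{f>\ell-\eps\}\cap\Lambda_{3n}$, and let $\cC$ be its component in $\{f>\ell-5\eps\}\cap\Lambda_{4n}$. Some patch has at least $\eta_1m^d/16$ points $z$ that are not thin and lie within distance $r$ of $\cC_0$. Since $\cC_0$ has diameter at least $n$, it crosses from $\Lambda_r(z)$ to $\partial\Lambda_{2r}(z)$. Therefore $|\cC\cap\Lambda_{4r}(z)|\ge r^d(\log r)^{-A_1}$ for each such $z$.

Each point of $\R^d$ lies in at most $(8r+1)^d$ of the cubes $\Lambda_{4r}(z)$. So the cube $X$ of side $3m$ concentric with the patch satisfies
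\[
|\cC\cap X|\ge c\,\eta_1(\log r)^{-A_1}m^d\ge(\log\log n)^{-A_1-3}(5m)^d .
\]
Replacing $\eps$ by $\eps/5$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BFHT} A.-S. Bonnet-Ben Dhia, S. Fliss, C. Hazard and A. Tonnoir. A Rellich type theorem for the Helmholtz equation in a conical domain. \emph{C. R. Math.} 354 (2016), 27--32.
\bibitem{Cha} S. Chatterjee. An error bound in the Sudakov--Fernique inequality. arXiv:math/0510424.
\bibitem{CLSX} Y. Cheng, S.-H. Liu, Q.-M. Shao and J.-Y. Xu. Three quantitative central limit theorems for the unbounded excursion component of a Gaussian field. arXiv:2610.37240.
\bibitem{CCK} V. Chernozhukov, D. Chetverikov and K. Kato. Comparison and anti-concentration bounds for maxima of Gaussian random vectors. \emph{Probab. Theory Related Fields} 162 (2015).
\bibitem{CMN} A. Chiarini, S. Muirhead and M. Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062.
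\bibitem{DERST} S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov and V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.
\bibitem{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023).
\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).
\bibitem{DRRV} H. Duminil-Copin, A. Rivera, P.-F. Rodriguez and H. Vanneuville. Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\ge3$. \emph{Ann. Probab.} 51 (2023).
\bibitem{GM} G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).
\bibitem{Hor} L. H\"ormander. Lower bounds at infinity for solutions of differential equations with constant coefficients. \emph{Israel J. Math.} 16 (1973).
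\bibitem{Hut} T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1 (2020).
\bibitem{Led} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. Amer. Math. Soc., 2001.
\bibitem{McA1} M. McAuley. Three central limit theorems for the unbounded excursion component of a Gaussian field. 2026.
\bibitem{McA2} M. McAuley. Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association. arXiv:2601.04002.
\bibitem{Mui23} S. Muirhead. A sprinkled decoupling inequality for Gaussian processes and applications. arXiv:2302.06309.
\bibitem{Mui24} S. Muirhead. Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition. arXiv:2206.10724.
\bibitem{MRV} S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.} 51 (2023).
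\bibitem{MW} S. Muirhead and I. Wigman. The giant component of excursion sets of spherical Gaussian ensembles: existence, uniqueness, and volume concentration. arXiv:2406.09659.
\bibitem{NS} C. M. Newman and L. S. Schulman. Infinite clusters in percolation models. \emph{J. Stat. Phys.} 26 (1981).
\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio. Every decision tree has an influential variable. \emph{Proc. 46th IEEE FOCS} (2005).
\bibitem{PT} G. Peccati and N. Turchi. The discrepancy between min-max statistics of Gaussian and Gaussian-subordinated matrices. \emph{Stochastic Process. Appl.} 158 (2023).
\bibitem{Rath} B. R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{Sev22} F. Severo. Sharp phase transition for Gaussian percolation in all dimensions. arXiv:2105.05219.
\bibitem{Sev24} F. Severo. Uniqueness of unbounded component for level sets of smooth Gaussian fields. arXiv:2208.04340.
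\bibitem{Szn} A.-S. Sznitman. Decoupling inequalities and interlacement percolation on $G\times\Z$. \emph{Invent. Math.} 187 (2012).
\bibitem{Tan} K. Tanguy. Some superconcentration inequalities for extrema of stationary Gaussian processes. \emph{Statist. Probab. Lett.} 106 (2015).
\bibitem{Tim} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\end{thebibliography}

\end{document}
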